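\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\sa}{{\sf a}}
\newcommand{\sfb}{{\sf b}}
\newcommand{\sfc}{{\sf c}}
\newcommand{\sm}{{\sf m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Landau's equation of state for the Ising model\\
above four dimensions:\\ a random current analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Landau's theory of the critical point is asymptotically exact
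for the nearest-neighbour Ising model on $\Z^d$, in every dimension $d\ge5$.
The magnetisation obeys the cubic equation of state in a full neighbourhood
of the critical point in the plane of temperature and magnetic field,
including the ordered phase. In particular, the spontaneous magnetisation and
the critical isotherm are asymptotic to pure powers, and the specific heat has
a jump of the predicted size. The magnetisation was previously known only up to
constant factors. The proof uses no small parameter and no expansion. Random
currents show that the rescaled magnetisation solves Burgers' equation, and a
computation deep in the high-temperature phase identifies the solution.
\end{abstract}

\section{Introduction and main result}

The renormalisation group predicts that, in dimensions $d\ge4$, the
thermodynamics of a ferromagnet near its critical point is given by minimising
a quartic polynomial. The coefficients of the polynomial should be constant for
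$d>4$, and should vary logarithmically for $d=4$ \cite{LK69,BGZ73}. On $\Z^d$,
the rigorous results with exact asymptotics concern a single ray of the phase
diagram, on which the field is zero and the temperature is at least critical. In
this paper we prove the prediction in all directions, for the Ising model with
$d\ge5$.

\subsection{The Ising model}

For a box $\Lambda\subset\Z^d$, $\beta>0$ and $h\ge0$, a configuration
$\sigma\in\{\pm1\}^\Lambda$ has weight
\[
 \exp\Big(\beta\sum_e\sigma_e+h\sum_x\sigma_x\Big),
\]
where $e=\{x,y\}$ runs over nearest-neighbour edges and
$\sigma_e=\sigma_x\sigma_y$. The \emph{pressure} $f(\beta,h)$ is the limit, as
$\Lambda\uparrow\Z^d$, of $|\Lambda|^{-1}$ times the logarithm of the total
weight. Let $\la\cdot\ra$ denote the infinite volume plus state, and write
$\la X;Y\ra=\la XY\ra-\la X\ra\la Y\ra$. The \emph{magnetisation},
\emph{susceptibility} and \emph{energy} are
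\[
 M(\beta,h)=\la\sigma_0\ra,\qquad
 \chi(\beta,h)=\sum_x\la\sigma_0;\sigma_x\ra,\qquad
 E(\beta,h)=\sum_{i=1}^d\la\sigma_0\sigma_{e_i}\ra .
\]
For $h>0$ these equal $\partial_hf$, $\partial_h^2f$ and $\partial_\beta f$. The
\emph{spontaneous magnetisation} $M(\beta,0)=\lim_{h\downarrow0}M(\beta,h)$ is
positive exactly when $\beta$ exceeds the critical value $\beta_c$. We write
$p\sim q$ if $p=(1+o(1))q$, and $p\asymp q$ if $p/q$ is bounded above and below.

\subsection{Main result}

Given $\sa,\sfb>0$, Landau's function is
\begin{equation}\label{e:L}
 \mathcal L(\eps,h)=\max_{m\in\R}
 \Big(hm+\tfrac12\sa\eps m^2-\tfrac14\sfb m^4\Big).
\end{equation}
For $h\ge0$, its largest maximiser $\sm(\eps,h)$ is the largest real root of
the \emph{equation of state}
\begin{equation}\label{e:eos}
 h=\sfb\,\sm^3-\sa\eps\,\sm .
\end{equation}

\begin{theorem}\label{thm:eos}
Let $d\ge5$. There exist $\sa,\sfb>0$ such that, as $(\eps,h)\to(0,0)$ in any
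manner with $h\ge0$,
\begin{equation}\label{e:main}
 M(\beta_c+\eps,h)\sim\sm(\eps,h).
\end{equation}
In particular,
\[
 M(\beta_c+\eps,0)\sim(\sa\eps/\sfb)^{1/2}\quad(\eps\downarrow0),
 \qquad
 M(\beta_c,h)\sim(h/\sfb)^{1/3}\quad(h\downarrow0).
\]
If also $\eps\le Ah^{2/3}$ for some fixed $A$, then
$\chi(\beta_c+\eps,h)\sim(3\sfb\sm^2-\sa\eps)^{-1}$.
\end{theorem}

The second theorem gives the pressure, and shows that the specific heat is
discontinuous. Let $f_c=f(\beta_c,0)$ and $E_c=E(\beta_c,0)$.

\begin{theorem}\label{thm:f}
Let $d\ge5$. There exists $\sfc>0$ such that, as $(\eps,h)\to(0,0)$ with
$h\ge0$,
\[
 f(\beta_c+\eps,h)=f_c+E_c\eps+\tfrac12\sfc\eps^2+\mathcal L(\eps,h)
 +o(\eps^2+h^{4/3}).
\]
In particular, $E(\cdot,0)$ has left derivative $\sfc$ and right derivative
$\sfc+\sa^2/(2\sfb)$ at $\beta_c$.
\end{theorem}

\subsection{Discussion}

Theorem~\ref{thm:eos} establishes Widom's scaling form of the equation of state
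\cite{Wido65}, with a scaling function that is the same for all $d\ge5$. The
two constants $\sa,\sfb$ determine four amplitudes: those of the spontaneous
magnetisation, the critical isotherm, the high-temperature susceptibility and
the specific heat jump. Thus the two universal relations among these amplitudes
hold as well.

The starting point for this work is the analysis by Bauerschmidt, Brydges and
Slade of the susceptibility of the $4$-dimensional weakly self-avoiding walk
\cite{BBS15}, and of the $|\varphi|^4$ model \cite{BBS14}. There, as in
\cite{HT87}, the renormalisation group gives asymptotic formulas at weak
coupling, in zero field, on the high-temperature side. The lace expansion
\cite{Saka07} and the random walk method of \cite{DMPS26} also require a small
parameter and work on that side. For hierarchical models, both sides of the
transition were treated by Bleher and Sinai \cite{BS75}.

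For the nearest-neighbour Ising model with $d\ge5$, Aizenman \cite{Aize82}
proved that $\chi(\beta_c-\eps,0)\asymp\eps^{-1}$, and Sokal \cite{Soka79}
proved that the specific heat is bounded for $\beta<\beta_c$. Aizenman and
Fern\'andez \cite{AF86} proved that $M(\beta_c,h)\asymp h^{1/3}$ and
$M(\beta_c+\eps,0)\asymp\eps^{1/2}$. Recent work has determined the critical
two-point function up to constants \cite{DP24}, and the scaling of the mass
\cite{Pani26}. The result closest to ours is Panis's formula
$\chi(\beta_c-\eps,0)\sim{\rm const}\,\eps^{-1}$ \cite{Pani24}, which is the
case $h=0$ of the last assertion of Theorem~\ref{thm:eos}. We know of no earlier
asymptotic formula for the magnetisation, and no proof of the jump, for this
model in any fixed dimension.

Several ideas in the proof are borrowed. The insertion of an intermediate point
in Section~\ref{sec:loc} comes from the mixing theorem of Aizenman and
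Duminil-Copin \cite{AD21}, and the resulting local limit is a version of the
incipient infinite cluster of \cite{Pani24}. Burgers' equation is the classical
equation of the Curie--Weiss model, and its characteristics underlie the
extrapolation arguments of \cite{AF86}. The comparison of two states through
their energies, used in Section~\ref{sec:spont}, goes back to Lebowitz
\cite{Lebo77}.

The main difficulty is in the ordered phase. There the two-point function does
not decay, and the truncated two-point function is not monotone under removal of
edges, so the usual diagrammatic bounds are unavailable. We avoid this by
comparing two values of the field in one double current. One factor in the
resulting bubble is then a truncated function on the unperturbed lattice, and
the other is a backbone whose length is limited by the field. The quartic
coupling need only be computed for $\beta<\beta_c$, since Burgers' equation
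transports it everywhere else.

Two natural statements are not proved here. The first is the equation of state
with logarithmic coefficients for $d=4$, as our proof needs a finite bubble
diagram. The second is the asymptotic behaviour of $\chi(\beta_c+\eps,h)$ at
exactly $h=0$, for $\eps>0$. Theorem~\ref{thm:eos} gives the predicted value
$(2\sa\eps)^{-1}$ only if $h/\eps^{3/2}$ is sent to zero after $\eps$.

\subsection{Organisation}

In Section~\ref{sec:rc}, we recall the known bounds and the random current
representation. In Section~\ref{sec:loc}, we show that a current with one source
has a local limit at the critical point, independent of the direction of
approach. In Section~\ref{sec:energy}, we deduce that the energy is to leading
order an affine function of $M^2$, which defines $\sa$. In
Section~\ref{sec:b}, we compute the response of the susceptibility to a weak
field, which defines $\sfb$. In Section~\ref{sec:pf}, we prove
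Theorems~\ref{thm:eos}--\ref{thm:f}.

Throughout, $d\ge5$, $(\beta,h)$ is near $(\beta_c,0)$, and $M=M(\beta,h)$. We
write $|x|=\max\{1,\|x\|_\infty\}$ and $\Lambda_R=[-R,R]^d\cap\Z^d$. The inner
vertex boundary of $\Lambda_R$ is $\partial\Lambda_R$, and its set of edges is
$\mathcal E_R$. Constants $C$ may change from line to line.

\section{Random current representation}\label{sec:rc}

\subsection{Known bounds}

A \emph{graph} $H$ consists of a subset of $\Z^d$, couplings $J_e\in[0,\beta]$
on its edges, and the field $h$ at its vertices. We write
$M_H(x)=\la\sigma_x\ra_H$ and $\Gamma_H(x,y)=\la\sigma_x;\sigma_y\ra_H$. The
graph $H\setminus D$ is obtained by deleting the vertices of $D$, and a
correlation which involves a deleted vertex is zero. A \emph{pattern} is a
function $\pi$ from edges to $[0,1]$ which equals $1$ outside a finite set. We
also write $\pi$ for the graph on $\Z^d$ with couplings $\beta\pi_e$. The
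absence of a subscript refers to $\pi\equiv1$.

By Griffiths' inequalities, correlations are increasing in the couplings and in
the field, so $M_H\le M$. The GHS inequality \cite{GHS70} gives
\begin{equation}\label{e:ghs}
 \sum_y\Gamma_H(x,y)\le\frac Mh,\qquad
 \la\sigma_x;\sigma_v\sigma_{v'}\ra_H\le M\big(\Gamma_H(x,v)+\Gamma_H(x,v')\big),
\end{equation}
and shows that $M$ is concave in $h$. In particular,
$\partial_\beta M\le2dM\chi$.

The Gibbs state is unique if $h>0$, and also if $h=0$ and $\beta\le\beta_c$
\cite{AF86,ADS15}. Hence, for a fixed pattern, local expectations converge to
their critical values as $(\beta,h)\to(\beta_c,0)$.

The infrared bound \cite{FSS76} and the Messager--Miracle-Sol\'e inequalities
\cite{MM77}, both valid in a uniform field, give the first estimate in
\begin{equation}\label{e:ir}
 \Gamma(x,y)\le C|x-y|^{2-d},\qquad
 \la\sigma_x\sigma_y\ra_H\le C|x-y|^{2-d}+M^2,
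\end{equation}
and the second follows from it. By \cite{DP24}, the critical two-point function
$G$ obeys $G(x,y)\asymp|x-y|^{2-d}$. The bubble diagram $B=\sum_xG(0,x)^2$ is
thus finite. Finally, by \cite{Aize82,AF86},
\begin{equation}\label{e:mf}
 \chi(\beta,0)\le\frac C{\beta_c-\beta}\quad(\beta<\beta_c),
 \qquad M(\beta_c,h)\asymp h^{1/3}.
\end{equation}

For $\eps>0$ and $\bar M=M(\beta_c+\eps,h)$, the function
$y(\tau)=M(\beta_c+\eps-\tau,h+2d\bar M\tau)$ obeys $y'\ge2d\chi(\bar M-y)$.
Therefore $\bar M\le y(\eps)\le C(h+\eps\bar M)^{1/3}$, and so
\begin{equation}\label{e:Mup}
 M(\beta_c+\eps,h)\le C\big(|\eps|^{1/2}+h^{1/3}\big)
\end{equation}
for either sign of $\eps$.

\subsection{Currents and switching}

We follow \cite{Aize82,AF86}. Currents are defined in a finite box $\Lambda$,
and the limit $\Lambda\uparrow\Z^d$ is always taken before any other. The field
is represented by a \emph{ghost} vertex $\gh$, with $\sigma_\gh=1$, joined to
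each vertex by an edge of coupling $h$.

A current $n$ assigns $n_e\in\{0,1,\dots\}$ to each edge, and has weight
$w(n)=\prod_eJ_e^{n_e}/n_e!$. Its set of sources $\partial n$ consists of the
vertices at which the total incident current is odd. Let
\[
 Z_H=\sum_{\partial n=\varnothing}w(n),\qquad
 \W_H^A(n)=Z_H^{-1}w(n)\,1_{\partial n=A}.
\]
The measure $\W_H^A$ has total mass $\la\sigma_A\ra_H$. Sources are written as
words and read modulo $2$.

Let $H_1$ be equal to $H_0$, or be obtained from it by adding edges. Set
$\W^{A,A'}=\W^A_{H_1}\otimes\W^{A'}_{H_0}$, a measure on pairs $(n,n')$. We
write $x\con y$ if there is a path from $x$ to $y$ of edges \emph{of $H_0$},
possibly through $\gh$, on which $n+n'>0$. Clusters refer to this notion. The
\emph{switching lemma} states that, for any function $F$ of $n+n'$,
\begin{equation}\label{e:switch}
 \W^{A,A'}[F;\,x\con y]=\W^{Axy,\,A'xy}[F;\,x\con y].
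\end{equation}
We also use \emph{conditioning on a cluster}. If the added edges are ghost
edges, then given a cluster $D\not\ni\gh$ and the currents on the edges meeting
it, the rest of $(n,n')$ is a pair of independent currents on $H_1\setminus D$
and $H_0\setminus D$ with the remaining sources. When $H_0=H_1$, the same holds
for a cluster containing $\gh$, with $\gh$ treated as an ordinary vertex.

For the rest of this section, $H_0=H_1=H$. For $D\not\ni\gh$, let $W_H^{xy}(D)$
be the $\W^{xy,\varnothing}$-weight of the event that the cluster of $x$ is $D$.
Then
\begin{equation}\label{e:trunc}
 \Gamma_H(x,y)=\sum_DW_H^{xy}(D),\qquad
 W_H^{xy}(D)=w^{xy}(D)\,\big(Z_{H\setminus D}/Z_H\big)^2,
\end{equation}
where $w^{xy}(D)$ is a sum over currents on the lattice edges inside $D$, and
does not depend on $h$.

The next lemma is from \cite[Appendix~A]{AD21}.

\begin{lemma}\label{lem:two}
Let $S(x,y)=\la\sigma_x\sigma_y\ra_H$. For all $v,y,z,z'$, with $y=\gh$ allowed,
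\[
 \W^{vy,\varnothing}[v\con z,\ v\con z']
 \le S(v,z)S(z,z')S(z',y)+S(v,z')S(z',z)S(z,y).
\]
\end{lemma}

\begin{proof}
By \eqref{e:switch}, the left-hand side is $\W^{zy,vz}[z\con z']$. Let $D$ be
the cluster of $z'$ under $\W^{\varnothing,\varnothing}$. Let $X$ and $Y$ be the
factors in $[0,1]$ by which $S(v,z)$ and $S(z,y)$ change when $D$ is deleted.
By conditioning on $D$, the left-hand side equals
$S(v,z)S(z,y)\W^{\varnothing,\varnothing}[1-XY]$. We use $1-XY\le(1-X)+(1-Y)$,
the identity
\[
 S(v,z)\W^{\varnothing,\varnothing}[1-X]=\W^{vz,\varnothing}[z\con z']
 =S(v,z')S(z',z),
\]
and its counterpart for $Y$.
\end{proof}

\subsection{The backbone}

\begin{lemma}\label{lem:K}
For every graph $H$ with $h>0$, there is a kernel $K_H\ge0$ with the following
properties.

\smallskip\noindent(i)
$K_H(v,w)\le C|v-w|^{2-d}+M^2$, and $K_H\le G$ if $\beta\le\beta_c$.

\smallskip\noindent(ii)
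$\sum_wK_H(v,w)\le CM/h$.

\smallskip\noindent(iii)
The $\W_H^{vw}$-weight of the currents which do not connect $v$ to $\gh$ is at
most $K_H(v,w)$.

\smallskip\noindent(iv)
If $H'$ is obtained from $H$ by lowering couplings on edges which meet a set
$A\subset\Z^d$, or by deleting $A$, then
\[
 0\le M_H(v)-M_{H'}(v)\le M\sum_{w\in A}K_H(v,w).
\]
\end{lemma}

\begin{proof}
Order the edges at each vertex, with the ghost edge first. The \emph{backbone}
\cite{Aize82,AF86} of a current with sources $vy$ is the path which starts at
$v$ and, at each step, examines the unexamined incident edges in order and
traverses the first odd one. It stops on reaching $y$ or $\gh$.

For an initial segment $\gamma$ from $v$ to $w$, let $\bar\gamma$ be the set of
examined edges, and let $H-\bar\gamma$ be $H$ with these edges removed. The
currents whose backbone begins with $\gamma$ have weight
$\rho_H(\gamma)\la\sigma_w\sigma_y\ra_{H-\bar\gamma}$, where
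\[
 \rho_H(\gamma)=\prod_{e\in\gamma}\tanh J_e\Big/
 \Big\la\prod_{e\in\bar\gamma}(1+\sigma_e\tanh J_e)\Big\ra_{H-\bar\gamma}.
\]
By Griffiths' inequality, $\rho_H(\gamma)$ increases when couplings off $\gamma$
are lowered. Let $K_H(v,w)$ be the sum of $\rho_H(\gamma)$ over segments which
avoid $\gh$ and end at their first visit to $w$.

The choice $y=w$ gives (iii). Lowering the ghost couplings to zero shows that
$K_H$ is at most the zero-field two-point function of $H$, and this gives (i).

Next let $y=\gh$, so that $M_H(v)$ is the sum of $\rho_H$ over complete
backbones. Appending the edge $w\gh$ to $\gamma$ multiplies $\rho_H(\gamma)$ by
at least $\frac12\tanh h$, which gives (ii). The backbones which visit $w$ have
total weight at most $K_H(v,w)M$. Those which avoid $A$ have at least the same
weight in $H'$ as in $H$. This gives (iv).
\end{proof}

\section{Local limit of a current with one source}\label{sec:loc}

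\begin{prop}\label{prop:loc}
Fix a pattern $\pi$, a vertex $v$ and $r\ge1$. As $(\beta,h)\to(\beta_c,0)$ in
any manner with $h>0$, the ratio $M_\pi(v)/M$ has a limit $e_\pi(v)$. Also, the
marginals on $\mathcal E_r$ of $M^{-1}\W^{v\gh}_\pi$ and of $\W_\pi^\varnothing$
converge in total variation.
\end{prop}

\begin{proof}
We may take $v=0$. Let $S(L)=\sum_{z\in\Lambda_L}G(0,z)\asymp L^2$. Given an
integer $p$ and scales $L_1<\dots<L_p$, set
\[
 \phi=\frac1p\sum_{i=1}^p\frac{1_{\Lambda_{L_i}}}{S(L_i)},\qquad
 N=\sum_z\phi_z1_{0\con z}.
\]
Let $\mathbb E$ denote expectation for the probability measure
$M^{-1}\W^{0\gh,\varnothing}$ on the unperturbed lattice. By \eqref{e:switch},
$\mathbb EN=\sum_z\phi_z\la\sigma_0\sigma_z\ra\to1$. By Lemma~\ref{lem:two},
\[
 \limsup\mathbb EN^2\le\frac2{p^2}\sum_{i,j}U_{ij},\qquad
 U_{ij}=\frac1{S(L_i)S(L_j)}\sum_{z\in\Lambda_{L_i}}\sum_{z'\in\Lambda_{L_j}}
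 G(0,z)G(z,z').
\]
For $i\le j$ we have $U_{ij}\le S(L_i+L_j)/S(L_j)$. For $i>j$ we have
$U_{ij}\le B|\Lambda_{L_j}|/S(L_i)$. Thus $U_{ii}\le C$, and the scales can be
chosen so that $U_{ij}\le1+1/p$ for $i<j$, $U_{ij}\le1/p$ for $i>j$, and
$B/S(L_1)\le1/p$. With this choice, $\limsup\mathbb E(N-1)^2\le C/p$.

Let $\pi^n=\prod_e\pi_e^{n_e}$ and $\zeta_\pi=Z_\pi/Z$. The ratio $\zeta_\pi$ is
the expectation of a positive local function, so it has a positive limit. Since
$\pi^n\W^A(n)=\zeta_\pi\W_\pi^A(n)$, the switching lemma gives
\[
 \mathbb E[\pi^{n+n'}]=\zeta_\pi^2\frac{M_\pi(0)}M,\qquad
 \mathbb E[N\pi^{n+n'}]=\zeta_\pi^2\sum_z\phi_z\la\sigma_0\sigma_z\ra_\pi
 \frac{M_\pi(z)}M .
\]
The left-hand sides differ by at most $\mathbb E|N-1|$. Let $A$ be the set of
endpoints of the edges with $\pi_e<1$. By Lemma~\ref{lem:K}(i,iv), the limit
superior of $1-M_\pi(z)/M$ is at most $C\sum_{w\in A}G(z,w)$. Also
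$\sum_z\phi_zG(0,z)G(z,w)\le B/S(L_1)\le1/p$. Therefore
\[
 \limsup\Big|\frac{M_\pi(0)}M-\sum_z\phi_z\la\sigma_0\sigma_z\ra_{\pi,\beta_c,0}\Big|
 \le C_\pi\,p^{-1/2}.
\]
The sum does not depend on $(\beta,h)$, and $p$ is arbitrary, so $M_\pi(0)/M$
converges.

For patterns $\pi'$ supported on $\mathcal E_r$, the generating functions of the
two marginals are
\[
 M^{-1}\W_\pi^{0\gh}[\pi'^n]=\frac{\zeta_{\pi\pi'}}{\zeta_\pi}\frac{M_{\pi\pi'}(0)}M,
 \qquad
 \W_\pi^\varnothing[\pi'^n]=\frac{\zeta_{\pi\pi'}}{\zeta_\pi},
\]
and we have shown that these converge. The marginals are tight, because $n_e$
given its parity is a conditioned Poisson variable of bounded parameter. Hence
they converge.
\end{proof}

We denote the two limits by $\mathsf Q_\pi$ (for $v=0$) and $\mathsf P_\pi$. The
convergence of $\W^\varnothing_\pi$ also holds for $h=0$, $\beta<\beta_c$. For
$\beta<\beta_c$, let
\begin{equation}\label{e:Qbar}
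 \bar{\mathsf Q}_\beta=\chi(\beta,0)^{-1}\sum_y\W^{0y}
 \qquad\text{(in zero field)}.
\end{equation}
Its generating function is the limit as $h\downarrow0$ of that of
$M^{-1}\W^{0\gh}$, since $M_\pi(0)/h\to\sum_y\la\sigma_0\sigma_y\ra_\pi$. Hence
the marginals of $\bar{\mathsf Q}_\beta$ converge to those of $\mathsf Q_1$ as
$\beta\uparrow\beta_c$.

\section{Energy and magnetisation}\label{sec:energy}

Fix a neighbour $u$ of the origin. For $0\le h_0<h_1$, let $M_j=M(\beta,h_j)$
and
\[
 \Delta_\pi=\la\sigma_0\sigma_u\ra_{\pi,h_1}-\la\sigma_0\sigma_u\ra_{\pi,h_0}.
\]
We study $\Delta_\pi$ in two regimes.
\begin{itemize}
\item[(I)] Here $\pi\equiv1$, $\beta=\beta_c+ts^2$, $h_1=k_1s^3$ and
$0<h_0<h_1$. The limit is $s\downarrow0$, with $t$ bounded and $k_1>0$ fixed. By
\eqref{e:Mup}, $M_1\le Cs$.
\item[(II)] Here $\pi$ is arbitrary, $\beta<\beta_c$ and $h_0=0$. The limit is
$(\beta,h_1)\to(\beta_c,0)$.
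\end{itemize}

\begin{prop}\label{prop:energy}
There exist numbers $\alpha(\pi,u)\ge0$ such that the following hold, with
$\alpha=\alpha(1,u)$.

\smallskip\noindent(i)
In regime (I), $\Delta_1\ge\alpha M_1(M_1-M_0)-o(s^2)$, uniformly in $t$ and
$h_0$. If $h_0=k_0s^3$ with $k_0>0$ fixed, then
\[
 \Delta_1=\alpha(M_1^2-M_0^2)+o(s^2).
\]

\smallskip\noindent(ii)
In regime (II), $0\le\Delta_\pi\le M_1^2$, and $\Delta_\pi/M_1^2\to\alpha(\pi,u)$
for each fixed $\pi$.

\smallskip\noindent(iii)
There is a function $\eta(\rho)\to0$ $(\rho\to\infty)$ such that, in regime (II)
with $\rho$ fixed,
\[
 |\Delta_\pi-\Delta_{\pi'}|\le M_1^2\Big(\eta(\rho)+o(1)+C\sum_{w\in A}|w|^{2-d}\Big),
\]
uniformly in patterns $\pi\le\pi'$ which differ only on edges meeting a set $A$
disjoint from $\Lambda_\rho$.
\end{prop}

The rest of the section proves this. Let $H_0$ be the graph $\pi$ with field
$h_0$. Let $H_1$ be $H_0$ with an additional ghost edge of coupling $h_1-h_0$ at
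each vertex, so that $H_1$ has field $h_1$. Recall that the additional edges are
not used by $\con$.

\subsection{An identity}

Let $D$ be the cluster of $0$. Let $\W$ be the restriction of
$\W^{0\gh,\varnothing}$ to the event $\{0\ncon\gh\}$, and define
\[
 T_j=\W\big[M_{H_j\setminus D}(u)\big]\qquad(j=0,1).
\]

\begin{lemma}\label{lem:id}
In both regimes, $\Delta_\pi=T_1+T_0$, and
\begin{equation}\label{e:dens}
 \W[w\in D]\le CM_1|w|^{2-d}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:switch}, $\Delta_\pi=\W^{0u,\varnothing}[0\ncon u]$. On
$\{0\ncon\gh\}$, we condition on $D$. The current $n$ has the source $u$ outside
$D$, so this part contributes $T_1$.

On the rest of the event, $0\con\gh$ and $u\ncon\gh$. After switching, its
weight is $\W^{u\gh,0\gh}[u\ncon\gh]$. By conditioning on the cluster of $u$,
this is $T_0$ with $0$ and $u$ interchanged. In regime (I) the interchange is a
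symmetry. In regime (II) both expressions vanish.

For \eqref{e:dens}, write $\mu_j=M_{H_j}$. Two applications of \eqref{e:switch}
give
\[
 \W[w\in D]=\W^{w\gh,0w}[w\ncon\gh]
 =\mu_1(w)\la\sigma_0\sigma_w\ra_{H_0}-\W^{\varnothing,0\gh}[w\con\gh].
\]
By conditioning on the cluster of $w$ and using Griffiths' inequality,
\[
 \W^{\varnothing,0\gh}[w\ncon\gh]\le\mu_0(0)\,\W^{\varnothing,\varnothing}[w\ncon\gh]
 =\mu_0(0)\big(1-\mu_1(w)\mu_0(w)\big).
\]
Therefore $\W[w\in D]\le\mu_1(w)\Gamma_{H_0}(0,w)$. In regime (II),
$\Gamma_{H_0}\le G$. In regime (I), $\Gamma_{H_0}(0,w)$ converges to
$\Gamma(0,w)$ as $\Lambda\uparrow\Z^d$, uniformly in $w$ by uniqueness of the
Gibbs state, and \eqref{e:ir} applies.
\end{proof}

\subsection{Localisation}

Let $R\ge2$ and $r=R^d$. Let $D^R$ be the set of $w\in\Lambda_R$ which are
connected, within $\mathcal E_r$, to $0$ or to $\partial\Lambda_r$. This set is a
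function of $n+n'$ on $\mathcal E_r$. Define
\[
 T_j^R=\W\big[M_{H_j\setminus D^R}(u)\big].
\]

\begin{lemma}\label{lem:localise}
In regime (II), $|T_1-T_1^R|\le CM_1^2R^{4-d}$ for every $\pi$. In regime (I),
if $h_j\asymp s^3$, then for fixed $R$,
\[
 |T_j-T_j^R|\le M_1M_j\big(CR^{4-d}+o(1)\big).
\]
\end{lemma}

\begin{proof}
We first replace $D$ by $D\cap\Lambda_R$ in $T_j$. By Lemma~\ref{lem:K}(iv), the
error is at most
\begin{equation}\label{e:far}
 M_j\sum_{A\subset\Lambda_R}\sum_{w\notin\Lambda_R}
 \W[D\cap\Lambda_R=A,\ w\in D]\,K_{H_j\setminus A}(u,w).
\end{equation}
In regime (II), $K\le G$, and \eqref{e:dens} bounds this by $CM_1^2R^{4-d}$.

In regime (I), we divide the sum at $|w|=\ell=s^{-3/4}$. For $|w|\le\ell$ we use
Lemma~\ref{lem:K}(i), which is uniform in $A$. For $|w|>\ell$ we use
Lemma~\ref{lem:K}(ii) for each $A$ separately. With \eqref{e:dens}, this bounds
\eqref{e:far} by
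\[
 CM_1M_j\Big(R^{4-d}+M_j^2\ell^2+2^{|\Lambda_R|}\ell^{2-d}M_j/h_j\Big).
\]
Here $M_j^2\ell^2=O(s^{1/2})$, and $\ell^{2-d}M_j/h_j=O(s^{1/4})$ because
$d\ge5$.

Next we replace $D\cap\Lambda_R$ by $D^R$. These sets differ only if some
$w\in\Lambda_R\setminus D$ is connected to some $x\in\partial\Lambda_r$. Given
$D$, the currents outside it are sourceless. By \eqref{e:switch}, the
conditional probability that $w\con x$ is therefore at most
$\la\sigma_w\sigma_x\ra_{H_1}^2$. The sum of this over $w$ and $x$ is at most
$CR^dr^{3-d}\le CR^{-d}$ in regime (II), and at most $CR^{-d}+o(1)$ in regime
(I). Since $\W$ has mass at most $M_1$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:energy}}

Let $F_j=M_{H_j\setminus D^R}(u)$. By \eqref{e:switch},
\[
 T_j^R=\W^{0\gh,\varnothing}[F_j]-\W^{\varnothing,0\gh}[F_j].
\]
Proposition~\ref{prop:loc} applies to the marginals in both terms, and also to
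$F_j/M_j$. Since $F_j$ depends only on the sum of the two currents, the two terms
lead to the same limit. Thus
\begin{equation}\label{e:TR}
 T_j^R=(M_1-M_0)M_j\,\alpha_R(\pi)+o(M_1M_j),\qquad
 \alpha_R(\pi)=(\mathsf Q_\pi\otimes\mathsf P_\pi)\big[e_{\pi\setminus D^R}(u)\big].
\end{equation}
The error is uniform in $h_0$, because the limits in Proposition~\ref{prop:loc}
do not depend on how the critical point is approached.

By \eqref{e:TR} and Lemma~\ref{lem:localise}, in regime (II) every limit point
of $T_1/M_1^2$ lies within $CR^{4-d}$ of $\alpha_R(\pi)$. Hence $\alpha_R(\pi)$
has a limit $\alpha(\pi,u)$ as $R\to\infty$. Parts (i) and (ii) now follow from
Lemmas~\ref{lem:id}--\ref{lem:localise}, where for the inequality in (i) we
discard $T_0\ge0$.

For (iii), we choose $R$ with $r<\rho$ and compare $T_1^R$ for $\pi$ and $\pi'$.
Let $Y=\sum_{w\in A}|w|^{2-d}$. By Lemma~\ref{lem:K}(iv), the two versions of
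$F_1$ differ by at most $CM_1Y$, as do $M_\pi(0)$ and $M_{\pi'}(0)$.

The $\W^{0\gh}_\pi$-weight of a configuration $\xi$ on $\mathcal E_r$ is
\[
 \kappa_\pi\,w(\xi)\la\sigma_{\partial\xi}\sigma_0\ra_{\pi-\mathcal E_r},
 \qquad
 \kappa_\pi=\big\la e^{-\sum_{e\in\mathcal E_r}J_e\sigma_e}\big\ra_\pi .
\]
By Griffiths' inequality, this is at most $\kappa_\pi/\kappa_{\pi'}$ times the
$\W^{0\gh}_{\pi'}$-weight of $\xi$. The two graphs agree in $\Lambda_\rho$, so
the Markov property and the FKG inequality give
\[
 |\kappa_\pi/\kappa_{\pi'}-1|\le\theta:=C_r\sum_{x\in\Lambda_r}\la\sigma_x\ra^+_\rho ,
\]
where $\la\cdot\ra_\rho^+$ is the unperturbed measure with plus spins on
$\partial\Lambda_\rho$. With the bound on the total masses, this shows that the
two marginals are within $CM_1(\theta+Y)$ in total variation. The same argument
shows that the two sourceless marginals are within $C\theta$. Therefore
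\[
 |\Delta_\pi-\Delta_{\pi'}|\le CM_1^2\big(R^{4-d}+\theta+Y\big).
\]
For fixed $R$, the value of $\theta$ at $(\beta_c,0)$ tends to zero as
$\rho\to\infty$. We obtain (iii) by letting $R$ grow slowly with $\rho$. \qed

\section{The quartic coupling}\label{sec:b}

In this section, $\beta<\beta_c$ and $\chi_0=\chi(\beta,0)$.

\begin{prop}\label{prop:b}
There exists $\sfb\ge0$ such that, as $(\beta,h)\to(\beta_c,0)$ with
$\beta<\beta_c$ and $h>0$,
\[
 \chi_0-\chi(\beta,h)=(3\sfb+o(1))\chi_0^2M^2+O(\chi_0^3M^4+\chi_0^2h^2).
\]
\end{prop}

\begin{proof}
All currents in this proof are in zero field, and $D$ is the cluster containing
the sources. By \eqref{e:trunc},
\[
 \chi(\beta,h)=\sum_z\W^{0z,\varnothing}\big[e^{-2\Xi(D)}\big],\qquad
 \Xi(D)=\log\frac{Z_\Lambda(h)}{Z_\Lambda(0)}
 -\log\frac{Z_{\Lambda\setminus D}(h)}{Z_{\Lambda\setminus D}(0)} .
\]
Let $\pi(D,\tau)$ be the pattern equal to $\tau$ on the edges which meet $D$,
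and to $1$ elsewhere. Let $\Delta_\pi(e)$ be the increase in
$\la\sigma_e\ra_\pi$ when the field is raised from $0$ to $h$. Interpolation in
$\tau$ gives
\[
 \Xi(D)=|D|\log\cosh h+\sum_{x\in D}\psi_x(D),\qquad
 \psi_x(D)=\beta\sum_{e\ni x}\frac1{|e\cap D|}\int_0^1\Delta_{\pi(D,\tau)}(e)\,d\tau .
\]
By Proposition~\ref{prop:energy}(ii), $0\le\psi_x\le CM^2$. Since also
$M\ge\tanh h$, we have $0\le\Xi\le CM^2|D|$. By \eqref{e:switch} and
Lemma~\ref{lem:two},
\[
 \sum_z\W^{0z,\varnothing}[|D|]=\chi_0^2,\qquad
 \sum_z\W^{0z,\varnothing}[|D|^2]\le2\chi_0^3 .
\]
We may therefore expand the exponential to first order. We then translate $x$ to
the origin and apply \eqref{e:switch}, to obtain
\begin{align}
 \chi_0-\chi(\beta,h)
 &=2\sum_{y,z}\W^{yz,\varnothing}[\psi_0(D);\,0\in D]+O(\chi_0^3M^4+\chi_0^2h^2)
 \nonumber\\
 &=2\chi_0^2\,\bar{\mathbb E}[\psi_0(D)]+O(\chi_0^3M^4+\chi_0^2h^2).
 \label{e:transport}
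\end{align}
Under $\bar{\mathbb E}$, the set $D$ is the cluster of the origin in the sum of
two independent currents with the law $\bar{\mathsf Q}_\beta$ of \eqref{e:Qbar}.
It remains to prove that $\bar{\mathbb E}[\psi_0(D)]/M^2$ converges, since we can
then define its limit to be $3\sfb/2$.

By Lemma~\ref{lem:two}, the probability that $w\in D$ is at most $2G(0,w)$.
Proposition~\ref{prop:energy}(iii), with $A=D\setminus\Lambda_\rho$, thus gives
\begin{equation}\label{e:trim}
 \limsup M^{-2}\,\bar{\mathbb E}\big|\psi_0(D)-\psi_0(D\cap\Lambda_\rho)\big|
 \le C\big(\eta(\rho)+\rho^{4-d}\big).
\end{equation}
For each fixed finite set $D'\ni0$, the ratio $\psi_0(D')/M^2$ converges, by
Proposition~\ref{prop:energy}(ii) and dominated convergence.

Finally, the law of $D\cap\Lambda_\rho$ converges as $\beta\uparrow\beta_c$. To
see this, let $r\ge2\rho$ and consider the set of $w\in\Lambda_\rho$ connected
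within $\mathcal E_r$ to $0$ or to $\partial\Lambda_r$. Its law converges, by
the remark below \eqref{e:Qbar}. As in the proof of Lemma~\ref{lem:localise}, it
differs from $D\cap\Lambda_\rho$ with probability at most $C\rho^dr^{3-d}$, and
$r$ is arbitrary.

Hence $\bar{\mathbb E}[\psi_0(D\cap\Lambda_\rho)]/M^2$ converges for every
$\rho$. With \eqref{e:trim}, this completes the proof.
\end{proof}

\section{Proof of main result}\label{sec:pf}

We set $\sa=2d\alpha$, with $\alpha$ from Proposition~\ref{prop:energy}, and take
$\sfb$ from Proposition~\ref{prop:b}. For $t\in\R$ and $k\ge0$, let
\[
 m_s(t,k)=s^{-1}M(\beta_c+ts^2,ks^3).
\]
This function is increasing in both variables and concave in $k$. By
\eqref{e:Mup} it is locally bounded uniformly in $s$, and by \eqref{e:ghs},
\[
 \partial_km_s\le m_s/k,\qquad\partial_tm_s\le2d\,m_s\,\partial_km_s .
\]
Hence every sequence $s\downarrow0$ has a subsequence along which $m_s$ converges
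locally uniformly on $\R\times(0,\infty)$ to a locally Lipschitz function $m$.
We fix such a limit and show that $m=\sm$.

\subsection{Burgers' equation}

Let $0<k_0<k_1$ and $h_j=k_js^3$. Since $\partial_hf=M$ and $\partial_\beta f=E$,
\begin{equation}\label{e:maxwell}
 \partial_t\int_{k_0}^{k_1}m_s(t,k)\,dk=s^{-2}\big(E(\beta,h_1)-E(\beta,h_0)\big).
\end{equation}
By Proposition~\ref{prop:energy}(i), the right-hand side converges to
$\frac12\sa(m(t,k_1)^2-m(t,k_0)^2)$. Therefore
\begin{equation}\label{e:burgers}
 \partial_tm=\sa\,m\,\partial_km\qquad\text{almost everywhere.}
\end{equation}
By \eqref{e:mf}, $m(0,k)\asymp k^{1/3}$, and $m(t,k)\le Ck/|t|$ for $t<0$. Thus
$m$ depends on $t$, and so $\sa>0$. Also, the concave function $m(0,\cdot)$ has
an inverse $q$, which is convex and obeys $q(m)\asymp m^3$.

Fix a number $\bar m>0$. Along almost every line $\tau\mapsto(t+\tau,k-\sa\bar m\tau)$,
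the value $y(\tau)$ of $m$ obeys $y'=\sa(y-\bar m)\partial_km$. By Gronwall's
inequality and continuity, if $m=\bar m$ at one point of any such line, then
$m=\bar m$ on its entire intersection with $\{k>0\}$. For $t>0$ we follow the
line through $(t,k)$ back to $t=0$. For $t<0$, the lines issuing from $t=0$
cover every $k>0$. In both cases,
\begin{equation}\label{e:char}
 k=q(m)-\sa tm,\qquad m=m(t,k).
\end{equation}

\subsection{The critical isotherm}

Fix $t<0$. By \eqref{e:mf}, we can pass to a further subsequence along which
$s^2\chi(\beta_c+ts^2,0)$ has a finite limit $x$. Let $m>0$ be a point at which
$q$ is differentiable, and let $k$ be given by \eqref{e:char}. By concavity,
\[
 s^2\chi(\beta_c+ts^2,ks^3)=\partial_km_s(t,k)\to\frac1{q'(m)+\sa|t|}.
\]
Proposition~\ref{prop:b} therefore gives
\begin{equation}\label{e:limb}
 x-\frac1{q'(m)+\sa|t|}=3\sfb x^2m^2+O(x^3m^4),
\end{equation}
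with an error constant independent of $t$ and $m$. As $m\downarrow0$ we have
$q'(m)\to0$, so $x=1/(\sa|t|)$. After multiplication by $\sa^2t^2$,
\eqref{e:limb} becomes
\[
 \frac{\sa|t|\,q'(m)}{q'(m)+\sa|t|}=3\sfb m^2+O(m^4/|t|).
\]
The function $q$ does not depend on $t$, so we may let $t\to-\infty$ with $m$
fixed. This gives $q'(m)=3\sfb m^2$. Hence $q(m)=\sfb m^3$, and in particular
$\sfb>0$.

Equation \eqref{e:char} is now the equation of state \eqref{e:eos}. Since the
subsequence was arbitrary, we have proved that, as $s\downarrow0$,
\begin{equation}\label{e:conv}
 m_s(t,k)\to\sm(t,k)\quad(k>0),\qquad
 s^2\chi(\beta_c+ts^2,0)\to\frac1{\sa|t|}\quad(t<0).
\end{equation}

\subsection{The spontaneous magnetisation}\label{sec:spont}

Let $0<t_1<t_2$ and $k>0$. We integrate \eqref{e:maxwell} over $[t_1,t_2]$, with
$k_1=k$. The left-hand side is at most $k\,m_s(t_2,k)$. On the right-hand side we
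use the inequality of Proposition~\ref{prop:energy}(i). This is uniform in $h_0$,
so we can let $k_0\downarrow0$ with $s$ fixed. Since $m_s(t,0)\le m_s(t_2,0)$,
the result is
\[
 \frac\sa2\int_{t_1}^{t_2}m_s(t,k)\big(m_s(t,k)-m_s(t_2,0)\big)\,dt
 \le k\,m_s(t_2,k)+o(1).
\]
Let $\underline m=\liminf_{s\downarrow0}m_s(t_2,0)$. We let $s\downarrow0$ along
a sequence which attains $\underline m$, and then let $k\downarrow0$, to obtain
\[
 \int_{t_1}^{t_2}\sm(t,0)\big(\sm(t,0)-\underline m\big)\,dt\le0 .
\]
Letting $t_1\uparrow t_2$ gives $\underline m\ge\sm(t_2,0)$. The matching upper
bound follows from \eqref{e:conv} and monotonicity in $k$. For $t\le0$, both
$m_s(t,0)$ and $\sm(t,0)$ vanish. Thus $m_s\to\sm$ pointwise on
$\R\times[0,\infty)$. The convergence is locally uniform, because $m_s$ is
monotone and $\sm$ is continuous.

\subsection{Proof of Theorem~\ref{thm:eos}}

Given $(\eps,h)$, choose $s$ so that $\eps=ts^2$ and $h=ks^3$ with
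$\max\{|t|,k\}=1$. Then $\sm(\eps,h)=s\,\sm(t,k)$. Locally uniform convergence
gives \eqref{e:main}, unless $t=-1$ and $k\to0$.

In that case, we fix $k'>0$. For $0<k\le k'$, concavity shows that both
$m_s(-1,k)/k$ and $\partial_km_s(-1,k)$ lie between $\partial_km_s(-1,k')$ and
$s^2\chi(\beta_c-s^2,0)$. By \eqref{e:conv}, these bounds both tend to $1/\sa$ as
$s\downarrow0$ and then $k'\downarrow0$. This proves \eqref{e:main}, and also the
formula for $\chi$, in this case.

In the remaining cases of the formula for $\chi$, the parameter $k$ is bounded
below. The formula then follows from \eqref{e:conv}, since derivatives of concave
functions converge when their limit is differentiable. \qed

\subsection{Proof of Theorem~\ref{thm:f}}

Theorem~\ref{thm:eos} determines $f(\beta,h)-f(\beta,0)$. To find $f(\beta,0)$
for $\beta>\beta_c$, we cross $\beta_c$ at a large value of $k$, using the
following lemma.

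\begin{lemma}\label{lem:third}
If $M^3\le C_1h$, then in every box the pressure obeys
$|\partial_\beta^3f|\le CM/h$, with $C$ depending on $C_1$ but not on the box.
\end{lemma}

\begin{proof}
We first observe that, for every graph $H$ and all $w,x$,
\begin{equation}\label{e:bub}
 \sum_vK_H(w,v)\big(|x-v|^{2-d}+M^2\big)\le C .
\end{equation}
Indeed, by Lemma~\ref{lem:K}(ii), the term $M^2$ and the region $|x-v|>1/M$ both
contribute $O(M^3/h)$. By Lemma~\ref{lem:K}(i), the rest contributes $O(1)$.

Let $e=\{u,u'\}$ and $e'=\{v,v'\}$ be edges. By \eqref{e:switch},
$\la\sigma_e;\sigma_{e'}\ra_H=\W^{uu'vv',\varnothing}[u\ncon u']$. On this event,
at least one of the clusters of $u$ and $u'$ avoids $\gh$, and such a cluster
contains exactly one of $v,v'$. By conditioning on it,
\begin{equation}\label{e:EE}
 \la\sigma_e;\sigma_{e'}\ra_H=\sum\sum_DW_H^{uv}(D)
 \Big(M_{H\setminus D}(u')M_{H\setminus D}(v')+\tfrac12\Gamma_{H\setminus D}(u',v')\Big),
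\end{equation}
where the first sum is over the four orientations of $e$ and $e'$. The bracket is
at most $C|u-v|^{2-d}+M^2$. By Lemma~\ref{lem:K}(iii) and \eqref{e:bub}, it
follows that $\sum_{e'}\la\sigma_e;\sigma_{e'}\ra_H\le C$ for every $H$.

Now let $H=\Lambda$ with all couplings equal to $\beta$. Turning off the edges
which meet $D$, and using the bound just proved, gives
$|\partial_\beta\log(Z_{\Lambda\setminus D}/Z_\Lambda)|\le C|D|$. Also
$|\partial_\beta\log w^{uv}(D)|\le C|D|$, because this derivative is $\beta^{-1}$
times a conditional mean of the total current inside $D$. Thus $W^{uv}(D)$ has
logarithmic derivative $O(|D|)$.

By \eqref{e:trunc}, the second term of \eqref{e:EE} is a sum over pairs of
clusters $D,D'$ of the weights
$w^{uv}(D)w^{u'v'}(D')(Z_{\Lambda\setminus(D\cup D')}/Z_\Lambda)^2$. These have
logarithmic derivative $O(|D|+|D'|)$, and the roles of $D$ and $D'$ are
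symmetric. Finally, $\partial_\beta M_{\Lambda\setminus D}\le CM^2/h$ by
\eqref{e:ghs}. Altogether,
\[
 |\partial_\beta\la\sigma_e;\sigma_{e'}\ra|
 \le C\sum\sum_DW^{uv}(D)\Big(|D|\big(|u-v|^{2-d}+M^2\big)+M^3/h\Big).
\]
By \eqref{e:switch} and Lemma~\ref{lem:K}(iii),
\[
 \sum_DW^{uv}(D)|D|=\sum_w\W^{wv,uw}[w\ncon\gh]\le\sum_wK_\Lambda(u,w)K_\Lambda(w,v).
\]
We sum over $e'$, and use \eqref{e:bub} and Lemma~\ref{lem:K}(ii). This gives
$\sum_{e'}|\partial_\beta\la\sigma_e;\sigma_{e'}\ra|\le CM/h$, and the lemma
follows by averaging over $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:f}]
Let
\[
 \Phi_s(t,k)=s^{-4}\big(f(\beta_c+ts^2,ks^3)-f_c-E_cts^2\big).
\]
By convexity and homogeneity, it suffices to prove that
$\Phi_s(t,k)\to\frac12\sfc t^2+\mathcal L(t,k)$ pointwise. Since
$\partial_k\Phi_s=m_s$ and $\partial_k\mathcal L=\sm$,
\[
 \Phi_s(t,k)=\tfrac12\sfc t^2+\mathcal L(t,k)+\omega_s(t)+o(1),\qquad
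 \omega_s(t)=\Phi_s(t,0)-\tfrac12\sfc t^2-\mathcal L(t,0).
\]
For $h=0$ and $\beta\le\beta_c$, the Lebowitz inequality gives
$\la\sigma_e;\sigma_{e'}\ra\le C|u-v|^{4-2d}$, which is summable. By dominated
convergence, $\partial_\beta E(\beta,0)$ has a positive finite limit as
$\beta\uparrow\beta_c$. We define $\sfc$ to be this limit. Then
$\omega_s(t)\to0$ for $t\le0$.

Fix $t>0$, and take the third finite difference of $\Phi_s(\cdot,k)$ at the
points $t,0,-t,-2t$. For $k\ge(2t)^{3/2}$, the bound \eqref{e:Mup} gives
$M\le Ch^{1/3}$ throughout this range. By Lemma~\ref{lem:third}, the third
difference is then $O(t^3k^{-2/3})$. The same holds for
$\mathcal L(\cdot,k)=k^{4/3}\mathcal L(k^{-2/3}\,\cdot\,,1)$, which is smooth.
Therefore
\[
 \limsup_{s\downarrow0}|\omega_s(t)|\le Ct^3k^{-2/3}.
\]
The left-hand side does not depend on $k$, so it is zero. This proves the
expansion of $f$.

Finally, $\mathcal L(t,0)=\sa^2\max\{t,0\}^2/(4\sfb)$, and $E(\beta,0)$ lies
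between the one-sided derivatives of the convex function $f(\cdot,0)$. The
expansion can therefore be differentiated in $\eps$, which gives the statement
about $E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aize82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising
models, Parts I and II. \emph{Commun. Math. Phys.} {\bf 86} (1982), 1--48.

\bibitem{AD21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the
scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. Math.}
{\bf 194} (2021), 163--235.

\bibitem{ADS15} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random
currents and continuity of Ising model's spontaneous magnetization.
\emph{Commun. Math. Phys.} {\bf 334} (2015), 719--742.

\bibitem{AF86} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the
magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} {\bf 44}
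(1986), 393--454.

\bibitem{BBS14} R.~Bauerschmidt, D.C.~Brydges and G.~Slade. Scaling limits and
critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model.
\emph{J. Stat. Phys.} {\bf 157} (2014), 692--742.

\bibitem{BBS15} R.~Bauerschmidt, D.C.~Brydges and G.~Slade. Logarithmic
correction for the susceptibility of the 4-dimensional weakly self-avoiding
walk: a renormalisation group analysis. \emph{Commun. Math. Phys.} {\bf 337}
(2015), 817--877.

\bibitem{BS75} P.M.~Bleher and Ya.G.~Sinai. Critical indices for Dyson's
asymptotically-hierarchical models. \emph{Commun. Math. Phys.} {\bf 45} (1975),
247--278.

\bibitem{BGZ73} E.~Br\'ezin, J.C.~Le Guillou and J.~Zinn-Justin. Approach to
scaling in renormalized perturbation theory. \emph{Phys. Rev. D} {\bf 8} (1973),
2418--2430.

\bibitem{DMPS26} H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade. A random
walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

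\bibitem{DP24} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near)
critical Ising and $\varphi^4$ models' two-point functions. arXiv:2404.05700.

\bibitem{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase
transitions and continuous symmetry breaking. \emph{Commun. Math. Phys.}
{\bf 50} (1976), 79--95.

\bibitem{GHS70} R.B.~Griffiths, C.A.~Hurst and S.~Sherman. Concavity of
magnetization of an Ising ferromagnet in a positive external field.
\emph{J. Math. Phys.} {\bf 11} (1970), 790--795.

\bibitem{HT87} T.~Hara and H.~Tasaki. A rigorous control of logarithmic
corrections in four-dimensional $\varphi^4$ spin systems, II.
\emph{J. Stat. Phys.} {\bf 47} (1987), 99--121.

\bibitem{LK69} A.I.~Larkin and D.E.~Khmel'nitskii. Phase transition in uniaxial
ferroelectrics. \emph{Soviet Physics JETP} {\bf 29} (1969), 1123--1128.

\bibitem{Lebo77} J.L.~Lebowitz. Coexistence of phases in Ising ferromagnets.
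\emph{J. Stat. Phys.} {\bf 16} (1977), 463--476.

\bibitem{MM77} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and
boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} {\bf 17}
(1977), 245--262.

\bibitem{Pani24} R.~Panis. The incipient infinite cluster of the FK-Ising model
in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model.
Preprint (2024).

\bibitem{Pani26} R.~Panis. Mass scaling of the near-critical Ising model in
dimensions $d\ge4$. arXiv:2608.24868.

\bibitem{Saka07} A.~Sakai. Lace expansion for the Ising model.
\emph{Commun. Math. Phys.} {\bf 272} (2007), 283--344.

\bibitem{Soka79} A.D.~Sokal. A rigorous inequality for the specific heat of an
Ising or $\varphi^4$ ferromagnet. \emph{Phys. Lett. A} {\bf 71} (1979), 451--453.

\bibitem{Wido65} B.~Widom. Equation of state in the neighborhood of the critical
point. \emph{J. Chem. Phys.} {\bf 43} (1965), 3898--3905.

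\end{thebibliography}

\end{document}
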